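\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{corA}[thm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\ord}{\op{ord}}
\newcommand{\ram}{\op{ram}}
\newcommand{\bbc}{{\mathbb C}}
\newcommand{\bbq}{{\mathbb Q}}
\newcommand{\bbz}{{\mathbb Z}}
\newcommand{\bbp}{{\mathbb P}}
\newcommand{\bbl}{{\mathbb L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}

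\title{Large local systems and Zariski openness of hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in an arbitrary projective family Kobayashi hyperbolicity is a Zariski open condition at every fiber which carries a large local system. More generally, at such a fiber the locus swept out by entire curves varies algebraically.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns Lang's question \cite{lang} of whether hyperbolicity is Zariski open in algebraic families. We give a positive answer at every fiber which carries a large local system. Nothing is assumed about the other fibers or about the singularities of the family. The answer was known for families which are finite over an abelian scheme, and we review that case first.

\subsection{Entire curves in families}

An {\em entire curve} in a complex projective variety $X$ is a non-constant holomorphic map $\bbc\to X$. The {\em special set} $\Sp(X)$ is the Zariski closure of the union of all entire curves. By Brody's theorem \cite{brody}, $X$ is Kobayashi hyperbolic if and only if $\Sp(X)=\emptyset$. The Green--Griffiths--Lang conjecture predicts that an irreducible $X$ is of general type if and only if $\Sp(X)\neq X$.

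For a projective morphism $f:X\to S$ let
\[
\Sp(X/S)\subset X
\]
be the Zariski closure of the union of the entire curves contained in fibers of $f$. The hyperbolic fibers form an open subset of $S$ in the Euclidean topology \cite{brody}. It is not known whether this subset is Zariski open; see \cite{bjk}, \cite{demailly} for discussions. Knowing the conjecture for each fiber does not decide the matter. New entire curves might appear over infinitely many subvarieties of $S$, just as elliptic curves of growing degree appear in a family of abelian surfaces.

For a single variety of maximal Albanese dimension the conjecture is a theorem of Kawamata \cite{kawamata} and Yamanoi \cite{yam15}. Brunebarbe formulated a relative conjecture and proved it in this abelian setting.

\bigskip
\noindent
{\bf Theorem (\cite[Theorem~A]{bru23})} {\em Suppose that $X$ is finite over a torsor under an abelian scheme over $S$. Then the union of the entire curves in the fibers of $f$ is Zariski closed. In particular the hyperbolic fibers form a Zariski open subset of $S$.}
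\bigskip

The non-abelian counterpart of a finite map to an abelian variety is a {\em large} local system, that is, one with infinite monodromy on every curve. The counterpart of a generically finite map is a {\em big} local system, for which this is required only of curves through a very general point. Large local systems exist, for example, on compact locally symmetric varieties of non-compact type, on Kodaira fibrations, on projective varieties with a finite period map, and on all varieties finite over products of these with abelian varieties.

For a single variety much is known. After the work of Zuo \cite{zuo} and Yamanoi \cite{yam10}, forms of the Green--Griffiths--Lang conjecture were proved for large complex local systems by Brunebarbe \cite{bru22}, for big reductive ones by Cadorel, Deng and Yamanoi \cite{cdy}, and for big local systems in positive characteristic by Deng and Yamanoi \cite{dy}. In families there is the following result of Deng, Mese and Wang, which is local in the Euclidean topology.

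\bigskip
\noindent
{\bf Theorem (\cite[Theorem~D]{dmw})} {\em Let $X_t$ be a smooth projective family over a disc. If $X_0$ carries a big reductive complex local system and $\Sp(X_0)\neq X_0$, then $\Sp(X_t)\neq X_t$ for all small $t$.}

\subsection{Statement of the main results}

From now on a local system may have coefficients in any field, and it need not be semisimple. Let $f:X\to S$ be a projective morphism of complex varieties and let $o\in S$.

\begin{thm}\label{thm-open}
If $X_o$ is Kobayashi hyperbolic and carries a large local system, then $X_s$ is Kobayashi hyperbolic for all $s$ in a Zariski neighborhood of $o$.
\end{thm}

This is the case $\Sp(X_o)=\emptyset$ of a statement about special sets.

\begin{thm}\label{thm-closed}
If $X_o$ carries a large local system, then
\[
\Sp(X/S)\cap X_o=\Sp(X_o).
\]
In particular, if every fiber carries some large local system, then $\bigcup_{s\in S}\Sp(X_s)$ is Zariski closed in $X$.
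\end{thm}

For big local systems we obtain the theorem of \cite{dmw} in the Zariski topology, with no smoothness or reductivity assumption.

\begin{thm}\label{thm-big}
Suppose that $X_o$ is irreducible and carries a big local system. If $X_o$ is of general type, or if $\Sp(X_o)\neq X_o$, then $X_o\not\subset\Sp(X/S)$. If in addition $f$ is flat with irreducible fibers, then $\Sp(X_s)\neq X_s$ for all $s$ in a Zariski neighborhood of $o$.
\end{thm}

This yields bounds in which the local system does not appear at all.

\begin{corA}\label{cor-uniform}
For all $\ell$ and $e$ there is a $d$ with the following property. Let $X\subset\bbp^\ell$ be irreducible, of general type and of degree at most $e$, and suppose that a desingularization of $X$ carries a big local system. Then $\Sp(X)$ lies in a hypersurface of degree at most $d$ which does not contain $X$.

In particular, on a minimal surface of general type with a big local system, the number and the canonical degrees of the curves of geometric genus at most one are bounded in terms of $K^2$.
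\end{corA}

\begin{rem}
Lang's question remains open at fibers with no large local system, for instance at simply connected ones.
\end{rem}

The difficulty in these statements is that the local system is given on one fiber only.

\begin{ex}
Let $X\to S$ be the universal principally polarized abelian surface with a level structure, and let $X_o$ be simple. Choose a primitive rank two sublattice $\Lambda\subset H_1(X_o,\bbz)$ on which the polarization is non-zero, and a rank one local system $\bbl$ whose monodromy has kernel $\Lambda$. Every curve generates $X_o$, so $\bbl$ is large. The orbit of $\bbl$ under $\pi_1(S,o)$ is infinite, so $\bbl$ does not extend to $X$, even after a dominant base change. Moreover $\bbl$ can be transported to a fiber in which $\Lambda$ spans a complex line, and there it is not even big.
\end{ex}

For this reason we use the local system only on very general fibers close to $X_o$. There it produces algebraic objects, namely multivalued one-forms and systems of Hodge bundles. These spread out over a Zariski open set. They may lose all relation to the local system in the process, but we show that they still control the entire curves.

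The paper is organized as follows. Section~\ref{sec-prelim} turns Zariski density of entire curves in a family into a birational property of one very general fiber, and sets up heights. Section~\ref{sec-spectral} contains the analytic estimates. Section~\ref{sec-big} applies them to varieties with a big local system. In Section~\ref{sec-main} we specialize to the given fiber and prove the results above. The standard properties of Weil functions are verified in an Appendix.

\subsection{Notation and terminology}

Varieties are reduced but may be reducible. A {\em manifold} is a smooth connected projective variety. A {\em curve in $X$} is a non-constant morphism to $X$ from a one-dimensional manifold. A {\em very general} point is one outside a suitable countable union of proper closed subsets. Bigness of a local system is preserved by generically finite dominant pullback and by restriction to a very general fiber of a fibration.

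An irreducible variety is of general type if its desingularization is. We use the standard fact that all subvarieties through a very general point of a variety of general type are of general type.

By a {\em general Albanese fiber} of a manifold $X$ we mean a general fiber $\Phi$ of the Stein factorization of its Albanese map. The image of $\pi_1(\Phi)$ in $\pi_1(X)$ is a normal subgroup which does not depend on $\Phi$.

\section{Preliminaries on generic entire curves}\label{sec-prelim}

\subsection{Ultraproducts and specialization}

Fix a non-principal ultrafilter on the natural numbers. The phrase ``almost all $n$'' refers to it. Let $\cC\subset\cM$ be the ultrapowers of $\bbc$ and of the field of meromorphic functions on $\bbc$. The field $\cC$ is uncountable and algebraically closed.

A {\em field of definition} of an irreducible complex projective variety $X$ will mean a countable algebraically closed $k\subset\bbc$ together with a model $X_k$.

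\begin{defi}
A {\em generic entire curve} in $X$ over $k$ is a field embedding $j:k(X)\to\cM$ with $j(k)\subset\cC$ and $j(k(X))\not\subset\cC$. We say that $X$ has {\em property} (U) if it has no generic entire curve.
\end{defi}

The restriction $j|_k$ need not be related to the inclusion $k\subset\bbc$. To see what the definition means, take finitely many algebraic objects over $k$. They are defined over a finitely generated $\bbq$-algebra $R\subset k$, and $j|_R$ is represented by homomorphisms $R\to\bbc$ indexed by almost all $n$. We denote the resulting specializations by a subscript $n$. A non-zero element of $R$ survives for almost all $n$. Hence every property which spreads from the generic point to an open subset of $\op{Spec}R$ holds for almost all specializations.

Now apply $j$ to the ratios of the homogeneous coordinates. We see that, once $j|_k$ is fixed, $j$ amounts to a sequence of entire curves $\gamma_n:\bbc\to X_n$ such that for each proper closed $Z\subset X_k$ we have $\gamma_n(\bbc)\not\subset Z_n$ for almost all $n$.

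\begin{lem}\label{lem-formal}
\begin{itemize}
\item[(a)] Property {\rm (U)} is independent of the field of definition and is a birational invariant.
\item[(b)] A manifold has {\rm (U)} if some connected finite \'etale cover of it has {\rm (U)}.
\item[(c)] Let $X\to Y$ be a surjective morphism of manifolds with connected fibers. If $Y$ and the very general fiber have {\rm (U)}, then so does $X$.
\item[(d)] Let $X\to Y$ be a surjective projective morphism of irreducible varieties with irreducible general fiber. If $\Sp(X/Y)=X$, then the very general fiber does not have {\rm (U)}.
\end{itemize}
\end{lem}

\begin{proof}
(a) Two models become isomorphic over a larger field of definition, so it suffices to compare $k\subset k'$. A generic entire curve over $k'$ restricts to one over $k$. Conversely let $j$ be given over $k$. Send a transcendence basis of $k'/k$ to elements of $\cC$ algebraically independent over the countable field $j(k(X))$, and extend this to $k'\to\cC$. As $k$ is algebraically closed, the images of $k'$ and $k(X)$ are linearly disjoint over that of $k$. So $j$ extends to $k'(X)$. Birational invariance is now clear.

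(b) The curves $\gamma_n$ lift to the specializations of the cover.

For (c) and (d) choose $k$ over which $X\to Y$ is defined. Suppose that $j:k(X)\to\cM$ maps $k(Y)$, but not $k(X)$, into $\cC$. Let $y\in Y(\bbc)$ lie in no proper closed subset defined over $k$. Evaluation at $y$ embeds $k(Y)$ in $\bbc$. Its algebraic closure $k_1$ is a field of definition of $X_y$, and $k_1(X_y)=k_1\otimes_{k(Y)}k(X)$. Extending $k(Y)\to\cC$ to $k_1$ we obtain a generic entire curve in $X_y$.

This proves (c), because (U) for $Y$ forces every generic entire curve in $X$ to map $k(Y)$ into $\cC$. In (d) we may assume $Y$ affine. Enumerate the proper closed subsets $Z_1,Z_2,\dots$ of $X$ defined over $k$. Choose an entire curve $\gamma_n$ which lies in a fiber but not in $Z_1\cup\dots\cup Z_n$. Then the previous paragraph applies to $j(\varphi)=(\varphi\circ\gamma_n)_n$.
\end{proof}

\subsection{Ramified curves and heights}\label{ssec-heights}

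Let $p:B\to\bbc$ be a finite holomorphic map from a connected Riemann surface. For a meromorphic function $\varphi$ on $B$ put $\varphi'=d\varphi/dp$. To a point $y\in B$ we attach two {\em places} $v$: the discrete place $v(\varphi)=\ord_y\varphi$ and the archimedean place $v(\varphi)=-\log|\varphi(y)|$. For a function $\lambda$ on $B$ and $r>1$ put
\begin{align*}
m(r,\lambda)&=\frac1{\deg p}\int_0^{2\pi}\sum_{p(y)=re^{i\vartheta}}\lambda(y)\,\frac{d\vartheta}{2\pi},\\
N(r,\lambda)&=\frac1{\deg p}\sum_{y\in B}\lambda(y)\log^+\frac r{\max(1,|p(y)|)}.
\end{align*}
If $\lambda$ is a function of places, we use its archimedean values in $m$ and its discrete values in $N$. The characteristic $T(r,\varphi)$ is $m+N$ applied to $\max(0,-v(\varphi))$. The characteristic of a map $(x_0:\dots:x_e)$ to $\bbp^e$ is $m+N$ applied to $\max_i(-v(x_i/x_0))$.

We need two classical facts about $\varphi\neq0$, namely Jensen's formula and the lemma on the logarithmic derivative (see \cite{noguchi}):
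\begin{align}
m(r,\log|\varphi|)&=N(r,\ord\varphi)+O(1),\label{eq-jensen}\\
m(r,\log^+|\varphi'/\varphi|)&=O(\log r+\log^+T(r,\varphi)).\label{eq-ldl}
\end{align}
The second holds for $r$ outside a set of finite measure.

\begin{defi}
Let $\Sigma\subset\bbp^e$ be a manifold defined over $k$. A {\em generic ramified curve} $g$ in $\Sigma$ consists of an embedding $k\to\cC$, finite maps $p_n:B_n\to\bbc$ as above, and holomorphic maps $g_n:B_n\to\Sigma_n$, such that:
\begin{itemize}
\item for each proper closed $Z\subset\Sigma_k$ we have $g_n(B_n)\not\subset Z_n$ for almost all $n$;
\item the characteristic $T_n(r)$ of $g_n$ satisfies $T_n(r)/\log r\to\infty$.
\end{itemize}
\end{defi}

Fix such a $g$. Fix also an ultrafilter on $(1,\infty)$ containing the complements of all sets of finite measure. For a sequence of functions $u_n(r)$ set
\[
\langle u\rangle=\lim_n\ \lim_r\ \frac{u_n(r)}{T_n(r)},
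\]
with both limits taken along the ultrafilters. Because the limit in $r$ is taken first, terms $O(\log r+\log T_n(r))$ contribute zero even when their constants and exceptional sets depend on $n$. Heights of this kind are familiar from the theory of globally valued fields \cite{gvf}. If $R_n$ is the ramification divisor of $p_n$, put
\[
\ram(g)=\langle N(r,R_n)\rangle .
\]

For a holomorphic one-form $\omega$ on $\Sigma_k$ we have
\begin{equation}\label{eq-forms}
\langle m(r,\log^+|g_n^*\omega/dp_n|)\rangle=0 .
\end{equation}
Indeed, $\Sigma_k$ has a finite open cover on whose members $\omega=\sum a_i\,du_i/u_i$ with $a_i$ regular and $u_i$ invertible. By compactness, at each point of $\Sigma_n$ one of these expressions has coefficients bounded by a constant depending only on $n$. So (\ref{eq-ldl}) applies.

Let $\cF$ be the ultraproduct of the fields of meromorphic functions on the $B_n$. It is a differential field with field of constants $\cC$. For $\varphi\in\cF$ put $h(\varphi)=\langle T(r,\varphi_n)\rangle$, and let
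\[
\cK=\{\varphi: h(\varphi)=0\}\ \subset\ \cF_0=\{\varphi:h(\varphi)<\infty\}.
\]
These are subfields containing $\cC$. The field $\cK$ is algebraically closed in $\cF$, since the characteristic of a root of a monic polynomial is at most the sum of those of its coefficients, up to $O(1)$. The curve $g$ embeds $k(\Sigma)$ in $\cF_0$. The image does not lie in $\cK$, because $T_n(r)\le\sum_iT(r,x_i/x_0)$.

The pole order of $\varphi_n'$ is at most twice that of $\varphi_n$ plus $R_n$. Together with (\ref{eq-ldl}) and (\ref{eq-forms}) this gives the following.

\begin{lem}\label{lem-small}
If $\ram(g)=0$, then $\cK$ is stable under the derivation, and it contains $(g_n^*\omega/dp_n)_n$ for every holomorphic one-form $\omega$ on $\Sigma_k$. \qed
\end{lem}

Next let $W\subset\bbp^l_{\cK}$ be an integral projective variety whose function field is embedded in $\cF_0$ over $\cK$. We assume that no coordinate vanishes identically on $W$, and write $A_\alpha=\cK[x_0/x_\alpha,\dots,x_l/x_\alpha]\subset\cF_0$. For each place $v$ of $B_n$ choose $\alpha=\alpha(v)$ with $v(x_i/x_\alpha)\ge0$ for all $i$. For a closed subscheme $Z\neq W$ choose non-zero generators $u_{\alpha i}$ of its ideal in each $A_\alpha$, and put
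\begin{gather*}
\lambda_Z(v)=\max\bigl(0,\min_i v(u_{\alpha(v)i})\bigr),\\
h(Z)=\langle m(r,\lambda_Z)+N(r,\lambda_Z)\rangle,\qquad
\bar h(Z)=\langle N(r,\min(1,\lambda_Z))\rangle .
\end{gather*}
Thus $0\le\bar h(Z)\le h(Z)<\infty$. The following properties are checked in the Appendix.

\begin{itemize}
\item[(H1)] $h(Z)$ and $\bar h(Z)$ do not depend on the choices. They are unchanged when $Z$ is pulled back by a dominant morphism $W'\to W$ compatible with the embeddings in $\cF_0$.
\item[(H2)] $h$ is monotone in $Z$ and additive for products of ideals. If $\op{supp}Z\subset\op{supp}Z'$, then $\bar h(Z)\le\bar h(Z')$, and $h(Z')=0$ implies $h(Z)=0$.
\item[(H3)] For an effective Cartier divisor $D$, the number $h(D)$ depends only on the linear equivalence class. It is positive if $D$ is big and $\dim W>0$.
\end{itemize}

\section{Spectral covers}\label{sec-spectral}

The two propositions of this section are uniform versions of estimates of Yamanoi for a single holomorphic curve \cite{yam10}, \cite{yam15} (see also \cite{cdy}). Lifting to a spectral cover with small ramification comes from these works, and the use of auxiliary sections vanishing to high order comes from them and from \cite{yam04}. For orbits of one-parameter subgroups of abelian schemes a uniform estimate was obtained in \cite{bru23}. Our curves are ramified and need not be linear. To handle them we work over the differential field $\cK$, in the manner of Buium \cite{buium}.

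\subsection{Ramification of lifted curves}

\begin{defi}
A {\em spectral cover} of a manifold $X$ is a finite Galois cover $\pi:\Sigma_0\to X$, with $\Sigma_0$ normal and connected, such that the Galois group faithfully permutes some finite set of distinct sections $\eta_i\in H^0(\Sigma_0,\pi^*\Omega^1_X)$. A desingularization $\Sigma$ of $\Sigma_0$ is called a {\em smooth spectral cover}.
\end{defi}

The identity is a spectral cover, and so is the compositum of two spectral covers. If a Galois element $\sigma$ fixes a point $z$, then $(\sigma^*\eta_i)(z)=\eta_i(z)$ for all $i$. Hence $\pi$ is \'etale outside the zero loci of the differences $\eta_i-\eta_j$, $i\neq j$.

\begin{prop}\label{prop-ram}
If $X$ has a generic entire curve, then each smooth spectral cover $\Sigma$ of $X$ has a generic ramified curve $g$ with $\ram(g)=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-formal}(a) we may assume that the cover, the $\eta_i$ and $\Sigma$ are defined over $k$. Replace each $\gamma_n$ by $\gamma_n\circ\exp$. This map is not rational, so its characteristic grows faster than $\log r$. Let $B_n$ be the normalization of a component of $\bbc\times_{X_n}\Sigma_{0,n}$ dominating $\bbc$. The induced maps to $\Sigma_{0,n}$ escape every proper closed subset defined over $k$. So they lift to $\Sigma_n$ and define a generic ramified curve $g$, with $\deg p_n\le\deg\pi$.

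Fix $i\ne j$. Let $\Xi\subset\Sigma$ be the preimage of the zero locus of $\eta_i-\eta_j$, and let $\chi_n$ be the indicator function of $g_n^{-1}(\Xi_n)$. It suffices to prove $\langle N(r,\chi_n)\rangle=0$. The section $\eta_i-\eta_j$ induces a holomorphic one-form $\tau\neq0$ on $\Sigma$ which vanishes at every point of $\Xi$.

Suppose first that $\xi_n=g_n^*\tau/dp_n$ is non-zero for almost all $n$. The function $\xi_n$ is the value of $\eta_i-\eta_j$ on the tangent vector $\gamma_n'$. So it is holomorphic and vanishes on $g_n^{-1}(\Xi_n)$. The claim follows from (\ref{eq-jensen}) and (\ref{eq-forms}).

Suppose now that $g_n^*\tau=0$ for almost all $n$. Let $A$ be the quotient of $\op{Alb}(\Sigma_k)$ by the largest abelian subvariety on which $\tau$ vanishes, and let $q:\Sigma_k\to A$ be the induced map. Then $\tau=q^*\bar\tau$ for an invariant form $\bar\tau$. The form $\tau$ vanishes on the abelian subvariety generated by the differences of points of a component of $\Xi$. Hence $q(\Xi)$ is finite.

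Let $I=q(\Sigma_k)$, of dimension $d\geq1$, and embed $A$ in a projective space. For $z\in q(\Xi)$ let $\phi_z$ be the formal primitive of $\bar\tau$ vanishing at $z$. Since $\tau\ne0$, it does not vanish on any branch of $I$ at $z$. Therefore
\[
\dim_k\widehat\cO_{I,z}/\bigl((\phi_z)+\mathfrak m_z^l\bigr)=O(l^{d-1}).
\]
Fix a positive integer $M$. As $h^0(I,\cO(\nu))$ grows like $\nu^d$, for large $\nu$ there is a non-zero $\sigma\in H^0(I,\cO(\nu))$ lying in $(\phi_z)+\mathfrak m_z^{M\nu}$ at each $z\in q(\Xi)$. This condition involves only finite jets of the $\phi_z$, so it holds for almost all specializations.

Let $y\in g_n^{-1}(\Xi_n)$. Since $g_n^*\tau=0$, the local primitive of $\bar\tau$ vanishing at $q(g_n(y))$ pulls back to zero near $y$. So $(q\circ g_n)^*\sigma$ vanishes at $y$ to order at least $M\nu$. By genericity it is not identically zero, and (\ref{eq-jensen}) gives
\[
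M\nu\,N(r,\chi_n)\le\nu\,T(r,q\circ g_n)+O(1)\le c\,\nu\,T_n(r)+O(1).
\]
Here $c$ is any integer for which $\cO_\Sigma(c)\otimes q^*\cO(-1)$ is globally generated. Thus $\langle N(r,\chi_n)\rangle\le c/M$ for every $M$.
\end{proof}

\subsection{Covers of maximal Albanese dimension}

\begin{prop}\label{prop-albanese}
Let $\Sigma$ be a manifold of general type and of maximal Albanese dimension. Then $\ram(g)>0$ for every generic ramified curve $g$ in $\Sigma$.
\end{prop}

\begin{proof}
Assume that $\ram(g)=0$. Let $a:\Sigma_k\to A$ be the Albanese map. View $g$ as a point of $\Sigma(\cF)$ and put $x=a(g)$. Let $V\subset\Sigma_\cK$ and $Q\subset A_\cK$ be the Zariski closures of $g$ and $x$ over $\cK$. Their function fields lie in $\cF_0$. They are geometrically integral because $\cK$ is algebraically closed in $\cF$, and $\dim V>0$ because $k(\Sigma)\not\subset\cK$.

The point $g$ lies over the generic point of $\Sigma_k$. Hence $V\to Q$ is generically finite. For the same reason $V$ is a base change of the generic member of a family of subvarieties which dominates $\Sigma_k$. So $V$ is of general type. We will show that its canonical class has height zero.

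\medskip\noindent
{\em Step 1: a derivation on $Q$.} Let $\omega_i$ be a basis of invariant one-forms on $A$ and let $\partial_i$ be the dual vector fields. By Lemma~\ref{lem-small} the elements $\xi_i=(g_n^*a^*\omega_i/dp_n)_n$ lie in $\cK$. Let $\partial$ be the derivation of $\cO_{A_\cK}$ which kills $\cO_A$ and differentiates the coefficients in $\cK$, and put
\[
\delta=\partial+\sum_i\xi_i\partial_i .
\]
By the chain rule $(\delta u)(x)=u(x)'$. So $\delta$ preserves the ideal of $Q$. It induces a derivation of $\cO_Q$ which agrees with that of $\cF$.

\medskip\noindent
{\em Step 2: $Q$ is smooth with trivial canonical bundle, and the only $\delta$-stable coherent ideals of $\cO_Q$ are $0$ and $\cO_Q$.} Let $W\subset Q$ be a non-empty closed subscheme with $\delta$-stable ideal. Extend $\partial$ and $\delta$ to $A_\cF$, and let $t_x$ be translation by $x$. The chain rule gives $\partial\circ t_x^*=t_x^*\circ\delta$. So the ideal of $W_\cF-x$ is stable under $\partial$.

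For any $\cC$-vector space $E$, a $\partial$-stable subspace of $E\otimes_\cC\cF$ is spanned by its intersection with $E$. (In a basis of $E$, the subspace is spanned by its vectors of minimal support. If such a vector has a coordinate equal to $1$, its derivative has smaller support and so vanishes.) Consequently $W_\cF=(W_0)_\cF+x$ for a closed subscheme $W_0\subset A_\cC$.

The transporter $\{t:(W_0)_\cK+t=W\}$ is a closed subscheme of $A_\cK$. It contains $x$, hence $Q$. Over $\cF$ it equals $x+\op{Stab}(W_0)$. Thus
\[
\dim Q\le\dim\op{Stab}(W_0)\le\dim W\le\dim Q,
\]
and $W=Q$. Applying this argument to $Q$ itself shows that $Q_\cF$ is a translate of an abelian subvariety.

\medskip\noindent
{\em Step 3: truncation.} For a closed subscheme $Z\neq Q$ with ideal $J$, let $Z^{(1)}$ be defined by $J+\delta J$. In each chart this ideal is generated by the $u_{\alpha i}$ and the $u_{\alpha i}'$. At archimedean places and at discrete places, respectively, we have
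\[
\lambda_Z\le\lambda_{Z^{(1)}}+\sum_{\alpha,i}\log^+|u'_{\alpha i}/u_{\alpha i}|,
\qquad
\lambda_Z\le\lambda_{Z^{(1)}}+\min(1,\lambda_Z)+R_n .
\]
By (\ref{eq-ldl}) and $\ram(g)=0$ it follows that
\begin{equation}\label{eq-trunc}
h(Z)\le h(Z^{(1)})+\bar h(Z).
\end{equation}
When $Z\mapsto Z^{(1)}$ is iterated, the ideals increase to a non-zero $\delta$-stable ideal. By Step~2 we reach the empty scheme. So $\bar h(Z)=0$ implies $h(Z)=0$.

\medskip\noindent
{\em Step 4: $h(Z)=0$ if $\op{codim}Z\ge2$.} We may assume $Z$ reduced, with ideal $J$. For $\sigma\in H^0(Q,\cO(\nu))$ write $\sigma_\alpha=\sigma/x_\alpha^\nu\in A_\alpha$. Let $F^j$ be the set of $\sigma$ such that $\delta^i\sigma_\alpha\in J$ for all $i<j$ and all $\alpha$. By the Leibniz rule $F^j$ is a $\cK$-subspace, and $\sigma\mapsto(\delta^j\sigma_\alpha\bmod J)_\alpha$ is a $\cK$-linear map $F^j\to H^0(Z,\cO(\nu))$ with kernel $F^{j+1}$. For fixed $M$ we get
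\[
\op{codim}F^{M\nu}\le M\nu\,h^0(Z,\cO(\nu))=O(\nu^{\dim Q-1}).
\]
So for large $\nu$ there is a non-zero $\sigma\in F^{M\nu}$.

Write each $\delta^i\sigma_\alpha$, $i<M\nu$, as an $A_\alpha$-linear combination of the generators of $J$. These finitely many identities involve finitely many coefficients from $\cK$. Discard the poles of these coefficients and the ramification points of $p_n$; this does not change $\bar h(Z)$. Let $y$ be a remaining point with $\lambda_Z(\ord_y)>0$, and let $\alpha=\alpha(\ord_y)$. All derivatives of $\sigma_\alpha$ of order less than $M\nu$ vanish at $y$, so $\ord_y\sigma_\alpha\ge M\nu$. If $H$ is a hyperplane section of $Q$, we conclude that
\[
M\nu\,\bar h(Z)\le h(\op{div}\sigma)=\nu\,h(H).
\]
As $M$ is arbitrary, $\bar h(Z)=0$, and Step~3 applies.

\medskip\noindent
{\em Step 5: the canonical class.} Let $\widetilde V$ be a desingularization of $V$ and let $b:\widetilde V\to Q$ be the induced map. By Step~2 the ramification divisor $K$ of $b$ is a canonical divisor. It is big, so $h(K)>0$ by (H3).

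Choose a reduced divisor $D\subset Q$ containing $b(K)$, and put $E=(b^*D)_{\rm red}$. If a component of $D$ lay in $D^{(1)}$, its prime ideal would be $\delta$-stable at its generic point, hence everywhere, contrary to Step~2. So $\op{codim}D^{(1)}\ge2$. By (\ref{eq-trunc}) and Step~4,
\[
h(b^*D)=h(D)\le\bar h(D)=\bar h(E)\le h(E).
\]
Thus $h(b^*D-E)=0$.

Let $P$ be a prime component of $K$. If $b(P)$ is a divisor, then $P$ has ramification index at least two, so it occurs in $b^*D-E$ and $h(P)=0$. Otherwise $h(P)\le h(b(P))=0$ by Step~4. Hence $h(K)=0$, a contradiction.
\end{proof}

Combining the two propositions we obtain:

\begin{cor}\label{cor-spectral}
A manifold has {\rm (U)} if it has a smooth spectral cover of general type and of maximal Albanese dimension. \qed
\end{cor}

\section{Big local systems}\label{sec-big}

The goal of this section is the following statement.

\begin{theo}\label{theo-U}
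A manifold of general type which carries a big local system has property {\rm (U)}.
\end{theo}

The division into rigid, unbounded and solvable cases is the customary one; compare \cite{zuo}, \cite{cce}, \cite{bru22}, \cite{cdy}.

\subsection{Variations of Hodge structure}

\begin{lem}\label{lem-vhs}
Let $Y$ be a manifold with a polarized complex variation of Hodge structure whose period map is an immersion at some point. Then $Y$ has {\rm (U)}.
\end{lem}

\begin{proof}
Fix an ample $H$ and put $d=\dim Y$. By \cite[Theorem~1 and Section~4]{simpson}, a Higgs bundle comes from a polarized complex variation if and only if it admits a grading as a system of Hodge bundles and is a direct sum of stable Higgs bundles with $c_1H^{d-1}=\op{ch}_2H^{d-2}=0$.

Let $(E,\theta)$ be the Higgs bundle of the given variation. Choose $k$ over which it is defined, together with its grading and such a direct sum decomposition. Suppose that $(\gamma_n)$ is a generic entire curve over $k$. Stability is an open condition and intersection numbers are constant in families. So for almost all $n$ the Higgs bundle $(E_n,\theta_n)$ comes from some polarized variation on $Y_n$.

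A period domain has holomorphic sectional curvature bounded above by a negative constant in horizontal directions \cite{griffiths-schmid}. Hence the period map of this variation is constant along $\gamma_n$, that is, $\theta_n(\gamma_n')=0$. So $\gamma_n(\bbc)\subset Z_n$, where $Z$ is the proper closed subset on which $\theta:T_Y\to\op{End}E$ fails to be injective. This contradicts genericity.
\end{proof}

\subsection{Bounded monodromy}

We use the following consequence of the theory of harmonic maps to buildings \cite{gromov-schoen}. It is the construction of the Katzarkov--Zuo reduction from the Albanese map of a spectral cover.

\bigskip
\noindent
{\bf Theorem (\cite{katzarkov}, \cite{zuo}, \cite[Section~3]{eyssidieux}; see also \cite{cdy})} {\em Let $X$ be a manifold and let $\rho$ be a linear representation of $\pi_1(X)$ over a non-archimedean local field. There is a smooth spectral cover $\Sigma$ of $X$ such that $\rho$ is bounded on the fundamental group of every manifold which maps to a fiber of the Albanese map of $\Sigma$.}
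\bigskip

The local field may have any characteristic. The statement is usually made for reductive $\rho$, which is enough because boundedness depends only on the semisimplification; see \cite[Section~2.1]{dy}.

We also recall an elementary fact. Let $F$ be a finitely generated field and let $t\in F$ be not integral over the image of $\bbz$. Then $F$ embeds in a non-archimedean local field with $|t|>1$. To see this, embed the subfield generated by $t$ in this way, send a transcendence basis over it to algebraically independent elements, and pass to a finite extension.

\begin{lem}\label{lem-bounded}
Every manifold $X$ has a smooth spectral cover $\Sigma$, with general Albanese fiber $\Phi$, such that every representation of $\pi_1(X)$ over a non-archimedean local field is bounded on $\pi_1(\Phi)$.
\end{lem}

\begin{proof}
Choose $\Sigma$ of the largest possible Albanese dimension. Given $\rho$, let $\Sigma'$ be a smooth spectral cover dominating both $\Sigma$ and the cover provided by the theorem. Then $\rho$ is bounded on the fundamental group of a general Albanese fiber $\Phi'$ of $\Sigma'$. By maximality $\dim\Phi'=\dim\Phi$, so $\Phi'$ maps onto a general Albanese fiber of $\Sigma$. The image of $\pi_1(\Phi')$ has finite index in $\pi_1(\Phi)$, and the lemma follows.
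\end{proof}

\subsection{Simple and solvable monodromy}

\begin{prop}\label{prop-simple}
Let $G$ be a connected simple complex group of adjoint type. If a manifold $Y$ has a big Zariski dense representation $\rho:\pi_1(Y)\to G$, then $Y$ has {\rm (U)}.
\end{prop}

\begin{proof}
Take $\Sigma$ and a very general $\Phi$ as in Lemma~\ref{lem-bounded}. The group $\Delta=\rho(\pi_1(\Sigma))$ has finite index in $\rho(\pi_1(Y))$, so it is Zariski dense. Hence so is each non-trivial normal subgroup of $\Delta$.

Suppose that $\Phi$ is a point. Then $\Sigma$ has maximal Albanese dimension. By \cite[Theorem~1]{kawamata} a very general fiber of its Iitaka fibration is birational to an abelian variety. The monodromy group of this fiber is an abelian normal subgroup of $\Delta$, so it is trivial. By bigness the fiber is a point. Thus $\Sigma$ is of general type, and Corollary~\ref{cor-spectral} applies.

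Suppose that $\dim\Phi>0$. Then $\rho(\pi_1(\Phi))$ is infinite and normal in $\Delta$, hence Zariski dense. Put $\ell=\dim G$ and let
\[
\mathcal R\subset\op{Hom}(\pi_1(Y),\op{SL}_\ell(\bbc))
\]
be the set of representations which are irreducible on $\pi_1(\Phi)$. It is Zariski open, it is defined over $\bbq$, and it contains $\op{Ad}\rho$.

Take $\rho'\in\mathcal R$ and embed the field generated by its matrix entries in a non-archimedean local field $K$. The group $\rho'(\pi_1(\Phi))$ is bounded, and it spans the matrix algebra by Burnside's theorem. Its $\cO_K$-span is therefore a lattice in the matrix algebra. This lattice is preserved under conjugation by $\rho'(\pi_1(\Sigma))$. So that group is bounded in $\op{PGL}_\ell(K)$, hence in $\op{SL}_\ell(K)$, and $\rho'$ is bounded.

It follows that all traces of all members of $\mathcal R$ are algebraic integers. They are therefore locally constant on $\mathcal R$, and each connected component of $\mathcal R$ is one conjugacy class. So $\op{Ad}\rho$ can be defined over a number field. It is bounded at all finite places, so it preserves a lattice over the ring of integers. Its Galois conjugates lie in $\mathcal R$. They are thus irreducible and rigid, and they underlie polarized complex variations of Hodge structure \cite[Lemma~4.5]{simpson}.

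The direct sum of these conjugates has discrete monodromy $\Gamma$. Its period map $Y\to\Gamma\backslash D$ is then a map of analytic spaces, and the monodromy is finite on every curve in a fiber. By bigness the map is generically finite. Now Lemma~\ref{lem-vhs} applies.
\end{proof}

The next lemma is known (see \cite{campana01}, \cite{cce}). We include the short deduction from the theorem of the fixed part.

\begin{lem}\label{lem-solvable}
If a manifold $X$ has a big complex representation $\rho$ with virtually solvable image, then a finite \'etale cover of $X$ has maximal Albanese dimension.
\end{lem}

\begin{proof}
Passing to a cover, we may assume that the image $\Delta$ of $\rho$ is upper triangular, that its image in the diagonal torus is torsion free, and that no \'etale cover of $X$ has larger Albanese dimension. Let $\Phi$ be a very general Albanese fiber and suppose that $\dim\Phi>0$.

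The image of $\pi_1(\Phi)$ in $H_1(X,\bbz)$ is finite, so the normal subgroup $\Delta_0=\rho(\pi_1(\Phi))$ of $\Delta$ is unipotent. It is finitely generated, and it is infinite by bigness. Hence $H=\op{Hom}(\Delta_0,\bbq)$ is a non-zero subspace of $H^1(\Phi,\bbq)$.

The monodromy of the smooth part of the Albanese fibration preserves $H$ and acts on it through the solvable group $\Delta$. The identity component of the algebraic monodromy group of a smooth projective family is semisimple \cite[4.2.6 and 4.2.9]{deligne}. So the action on $H$ has finite image.

Let $X'\to X$ be the \'etale cover defined by the kernel of the action of $\pi_1(X)$ on $H$. The smooth Albanese fibers of $X$ lift isomorphically to $X'$, and $H$ is invariant in the lifted family. By the theorem of the fixed part \cite[4.1.1]{deligne}, $H$ lies in the image of $H^1(X',\bbq)$. So the Albanese map of $X'$ is non-constant on the lifted fibers. Then $X'$ has larger Albanese dimension than $X$, a contradiction.
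\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-U}]
Let $\rho$ be a big representation of $\pi_1(X)$, with $X$ of general type. It is defined over a finitely generated field $F$.

Suppose that $F$ has positive characteristic, and take $\Sigma$ and $\Phi$ as in Lemma~\ref{lem-bounded}. By the fact recalled before that lemma, the eigenvalues of all elements of $\rho(\pi_1(\Phi))$ are algebraic over the prime field. So this finitely generated linear group is torsion, and therefore finite. By bigness $\Phi$ is a point. Since $\Sigma$ is of general type, Corollary~\ref{cor-spectral} applies.

In characteristic zero embed $F$ in $\bbc$ and use induction on $\dim X$, the case of a point being trivial. By Lemma~\ref{lem-formal} we may replace $X$ by \'etale covers and birational models. If the image of $\rho$ is virtually solvable, we conclude by Lemma~\ref{lem-solvable} and Corollary~\ref{cor-spectral}.

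Otherwise, after an \'etale cover, the Zariski closure of the image is connected and has a simple adjoint quotient $G$. By Selberg's lemma we may also assume that the induced $\rho_1:\pi_1(X)\to G$ has torsion free image. Let $X\dashrightarrow Y$ be the Shafarevich map of $\rho_1$ \cite{campana94}, \cite{kollar}. Among the subvarieties through a very general point, it contracts exactly those on which $\rho_1$ has finite monodromy. We may assume that it is a morphism of manifolds with connected fibers.

The representation $\rho_1$ is trivial on a general fiber, so it descends to a Zariski open subset of $Y$. A loop around a boundary divisor has a power which lifts to a contractible loop in $X$, so its monodromy is trivial. Thus $\rho_1$ descends to $Y$, where it is big and Zariski dense. In particular $\dim Y>0$, and $Y$ has (U) by Proposition~\ref{prop-simple}.

A very general fiber of $X\to Y$ is of general type and $\rho$ is big on it. So it has (U) by induction, and Lemma~\ref{lem-formal}(c) completes the proof.
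\end{proof}

\section{The main theorems}\label{sec-main}

All the results of the introduction follow from one pointwise statement.

\begin{theo}\label{theo-point}
Let $f:X\to S$ be a projective morphism and let $x\in X_o$. Suppose that a local system $\bbl$ on $X_o$ has infinite monodromy on every curve in $X_o$ through $x$. If $x\in\Sp(X/S)$, then $x$ lies on an irreducible subvariety of $X_o$ of positive dimension which is not of general type.
\end{theo}

\subsection{From the special fiber to a very general one}

Keep the hypotheses on $x$ and $\bbl$. Let $W\subset X$ be an irreducible closed subvariety containing $x$. Let $W'\to W$ be a projective desingularization, let $w\in W'$ lie over $x$, and let $W'\to S'$ be the Stein factorization of $W'\to S$.

\begin{lem}\label{lem-generize}
There is a non-empty Euclidean open subset $U\subset S'$ such that $W'_s$ carries a big local system for very general $s\in U$.
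\end{lem}

\begin{proof}
The fiber $X_o$ is a neighborhood retract in $X$ and $f$ is proper. So $\bbl$ extends to the preimage of an open neighborhood of $o$. Let $\Omega$ be the connected component containing $w$ of the preimage of this neighborhood in $W'$. It is the preimage of an open set $U\subset S'$.

Consider pointed curves in $W'$ which lie in a fiber over $S'$ and are non-constant in $X$. They are the members of countably many smooth families, each over a smooth irreducible variety $H$. Let $\op{ev}:H\to W'$ be evaluation at the marked point. We claim that if $\op{ev}$ is dominant, then $\bbl$ has infinite monodromy on each member of the family lying in $\Omega$. This implies the lemma, since a very general fiber lies neither in the exceptional locus of $W'\to W$ nor in the closure of the image of a non-dominant $\op{ev}$.

Suppose that some member in $\Omega$ has finite monodromy. Choose a smooth $\overline H\supset H$ on which $\op{ev}$ extends to a proper map. Let $\overline H{}^0$ be the connected component of $\op{ev}^{-1}(\Omega)\subset\overline H$ containing that member. Its image in $\Omega$ is a closed analytic subset with an interior point, so it is all of $\Omega$. The set $H\cap\overline H{}^0$ is connected, so $\bbl$ has finite monodromy on all the members it parametrizes.

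Choose a smooth algebraic curve $C\to\overline H$ which meets $H$ and sends a point $c$ to a point of $\overline H{}^0$ above $w$. Pull the family back and complete it to a smooth surface $P$, projective over $C$, with a morphism to $W'$. The marked points extend to a section, so the image of $P_c$ contains $w$.

Over a small disc around $c$, the fundamental group of a nearby fiber has an image of finite index in that of the total space. Hence $\bbl$ has finite monodromy on every component of $P_c$. The image of $P_c$ in $X$ is connected, lies in $X_o$ and contains $x$. It is not a point, because an $f$-ample bundle has positive degree on the fibers of $P$. So there is a curve in $X_o$ through $x$ on which $\bbl$ has finite monodromy, contrary to the hypothesis.
\end{proof}

\subsection{Back to the special fiber}

\begin{proof}[Proof of Theorem~\ref{theo-point}]
Let $W$ be an irreducible component of $\Sp(X/S)$ through $x$. Each entire curve in a fiber lies in a single component of $\Sp(X/S)$, so those lying in $W$ are Zariski dense in $W$. Those which meet the locus over which $W'\to W$ is an isomorphism lift to fibers of $W'\to S'$. Hence $\Sp(W'/S')=W'$, and the general fiber has dimension $e\ge1$.

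By Lemma~\ref{lem-formal}(d) the very general fiber $W'_s$ does not have (U). The Kodaira dimension of $W'_s$ is constant for very general $s$. So Lemma~\ref{lem-generize} and Theorem~\ref{theo-U} show that the very general fiber is not of general type.

Choose a smooth connected curve $C\to W'$ which sends a point $c$ to $w$ and meets a very general fiber. Let $P$ be the component of $W'\times_{S'}C$ dominating $C$. It contains the graph of $C\to W'$. The image of $P$ in $X\times C$ is flat over $C$, with fibers of pure dimension $e$. Its fiber over $c$ lies in $X_o$ and contains $x$. Let $Z$ be a component of this fiber through $x$.

In a desingularization of $P$, some component of the fiber over $c$ maps generically finitely onto $Z$. If $Z$ were of general type, so would be this component. But in a projective fibration of a smooth variety over a curve, the very general fiber is of general type as soon as one component of one fiber is \cite[Theorem~VI.4.3]{nakayama}. Hence $Z$ is not of general type.
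\end{proof}

To finish we need the known converse to the Green--Griffiths--Lang conjecture in our setting.

\begin{lem}\label{lem-converse}
If a manifold $Z$ carries a big local system and is not of general type, then $\Sp(Z)=Z$.
\end{lem}

\begin{proof}
In positive characteristic this is part of \cite[Theorem~C]{dy}. In characteristic zero we may take the local system to be complex. By \cite[Th\'eor\`eme~6.5]{cce}, a finite \'etale cover of $Z$ is then bimeromorphic to a smooth family of complex tori over a variety of general type. The tori have positive dimension because $Z$ is not of general type, and they are covered by entire curves.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-open} and \ref{thm-closed}]
Let $x\in\Sp(X/S)\cap X_o$ and let $Z\ni x$ be given by Theorem~\ref{theo-point}. The large local system pulls back to a big one on a desingularization of $Z$. By Lemma~\ref{lem-converse} we have $x\in Z=\Sp(Z)\subset\Sp(X_o)$. The other inclusion is obvious, and Theorem~\ref{thm-closed} follows.

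If $X_o$ is hyperbolic, the closed set $f(\Sp(X/S))$ therefore misses $o$. The fibers over its complement contain no entire curves, so they are Kobayashi hyperbolic by Brody's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-big}]
By Lemma~\ref{lem-converse}, $X_o$ is of general type in both cases. Let $x\in X_o$ be very general. The local system has infinite monodromy on all curves through $x$, and all subvarieties through $x$ are of general type. By Theorem~\ref{theo-point}, $x\notin\Sp(X/S)$. If $f$ is flat, then $f(X\setminus\Sp(X/S))$ is the required Zariski open neighborhood of $o$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-uniform}]
The varieties in question are among the fibers of one family $X\subset\bbp^\ell\times S$ with $S$ of finite type. By noetherian induction it suffices to find $d$ over a dense open subset of $S$, assuming that $S$ is irreducible and that these fibers are Zariski dense.

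After shrinking, $S$ is smooth and affine, the fibers are irreducible, and there is a desingularization $X'\to X$ which is smooth over $S$ and birational on each fiber. Theorem~\ref{thm-big} gives $\Sp(X'/S)\neq X'$, hence $\Sp(X/S)\ne X$. Choose a homogeneous polynomial with coefficients in $\cO(S)$ which vanishes on $\Sp(X/S)$ but not on $X$. Over a dense open subset of $S$ it does not vanish identically on any fiber. This proves the first assertion.

For a minimal surface of general type, apply it to the $5$-canonical model. Its degree is $25K^2$, and the dimension of the ambient space is bounded in terms of $K^2$ by Noether's inequality. A curve of geometric genus at most one either maps to a curve in the special set of this model or is a $(-2)$-curve. The number of $(-2)$-curves is less than $h^{1,1}$, which is also bounded in terms of $K^2$.
\end{proof}

\appendix

\section{Weil functions over the field $\cK$}

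We verify (H1)--(H3) of Section~\ref{ssec-heights} by the usual argument for Weil functions \cite{silverman}. Call a function of the places of $B_n$ {\em negligible} if, for almost all $n$, its absolute value is at most
\[
c\Bigl(\varepsilon_v+\sum_{\beta}|v(\beta)|\Bigr).
\]
Here $c$ is a constant, $\beta$ runs over a finite subset of $\cK^\times$, and $\varepsilon_v$ is $1$ at archimedean places and $0$ at discrete ones. Archimedean places at zeros and poles are ignored. Since $h(\beta)=h(1/\beta)=0$, negligible functions contribute nothing to $\langle m\rangle$ or $\langle N\rangle$.

An element $u\in A_\alpha$ is a polynomial in the $x_i/x_\alpha$ with coefficients in $\cK$. So $v(u)$ is bounded below by a negligible function on the places with $\alpha(v)=\alpha$. Let $s_i$ and $s'_j$ be finitely many sections of a line bundle on $W$, and suppose that the $s_i$ lie in the subsheaf generated by the $s'_j$. Writing the $s_i$ as combinations of the $s'_j$ in each chart, we get
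\begin{equation}\label{eq-weil}
\min_iv(s_i)\ \ge\ \min_jv(s'_j)-\text{(negligible)},
\end{equation}
where both sides are computed in one rational trivialization. Only finitely many identities are used, and they hold on $B_n$ for almost all $n$.

Let $Z$ have ideal $J$. Choose a line bundle $L$, sections $t_j$ generating $L$, and sections $s_i$ generating $J\otimes L$. By (\ref{eq-weil}), applied to the products $s_it'_j$ and $s'_it_j$ of two such choices, the function
\[
\min_iv(s_i)-\min_jv(t_j)
\]
is independent of the choice up to a negligible function. Taking $L=\cO(\nu)$ with $\nu$ large and $t_j=x_j^\nu$, we see that it equals $\lambda_Z$ up to a negligible function.

Such choices can be pulled back and multiplied. This gives (H1) and the additivity in (H2), and monotonicity is (\ref{eq-weil}). If $\op{supp}Z\subset\op{supp}Z'$, then a power of the ideal of $Z'$ lies in $J$. So $\lambda_Z$ is at most a multiple of $\lambda_{Z'}$ up to a negligible function, which gives the rest of (H2).

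If $D-D'=\op{div}\varphi$, then $\lambda_D-\lambda_{D'}-v(\varphi)$ is negligible, and $h(D)=h(D')$ by (\ref{eq-jensen}). For the hyperplane section $H=\{x_0=0\}$ we have $h(H)\ge h(x_i/x_0)$ for all $i$. If $\dim W>0$, some $x_i/x_0$ is not in $\cK$, so $h(H)>0$. A multiple of a big divisor is linearly equivalent to $H$ plus an effective divisor, and (H3) follows.

\end{document}
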